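\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RCD}{RCD^{\ast}}
\newcommand{\PP}{\mathsf{P}}

\begin{document}

\begin{center}
\Large A linear bound on the number of generators\\ of fundamental groups of $RCD$ spaces
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We bound the number of generators of fundamental groups under lower Ricci curvature bounds. With $C$ an absolute constant, we prove the following.
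\begin{itemize}
\item If $X$ is a compact $\RCD(0,N)$ space of rectifiable dimension $n$, every subgroup of $\pi_1(X)$ is generated by $Cn$ elements. The same holds under almost non-negative curvature. The order $n$ is optimal.
\item If $X$ is an $\RCD(K,N)$ space of diameter $\leq D$ with $K\leq 0$, then $\pi_1(X)$ is generated by $\exp(C(N+D\sqrt{|K|N}))$ elements.
\end{itemize}
The proofs rest on the Fisher information of the heat kernel and on a sparse linear system that is singular modulo $p$ but well conditioned over $\mathbb{R}$.
\end{abstract}

\section{Introduction}

Let $\RCD(K,N;D)$ be the class of $\RCD(K,N)$ spaces of diameter $\leq D$, and let $\gen(\Gamma)$ be the least number of generators of a group $\Gamma$. Santos-Rodr\'iguez and Zamora-Barrera \cite[Theorem 1]{SZ} proved that $\gen(\pi_1(X))\leq C(N,K,D)$ on this class, extending a theorem of Kapovitch--Wilking \cite{KW} for manifolds. Both proofs argue by contradiction and give no value for the constant. We find its order of magnitude under almost non-negative curvature, and we bound it explicitly in all cases.

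\subsection{Linear bounds}

\begin{thm}\label{linear}
There is an absolute constant $C$, and for each $N$ there is $\varepsilon(N)>0$, with the following property. If $X$ is an $\RCD(K,N;D)$ space of rectifiable dimension $n$ and $KD^2\geq-\varepsilon(N)$, then $\gen(H)\leq Cn$ for every subgroup $H\leq\pi_1(X)$. In particular, $\dim H_1(X;\mathbb{F})\leq Cn$ for every field $\mathbb{F}$.
\end{thm}

This applies to all closed $n$-manifolds with $\mathrm{Ric}\geq0$, and flat tori show that it is optimal up to the value of $C$. It is deduced from an estimate that needs no smallness assumption.

\begin{thm}\label{finite}
Let $Y\to X$ be a regular covering of compact $\RCD(K,N)$ spaces of rectifiable dimension $n$, with $K\leq 0$. Then every subgroup $H$ of the deck group satisfies
\[\gen(H)\leq Cn+2|K|\diam(Y)^2,\]
where $C$ is an absolute constant.
\end{thm}

\subsection{An explicit bound for all parameters}

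\begin{thm}\label{effective}
Let $X$ be an $\RCD(K,N)$ space with $K\leq0$, and suppose $\pi_1(X,x_0)$ is generated by loops of length $\leq D$. Then, with $C$ an absolute constant,
\[\gen(\pi_1(X))\leq\exp\big(C(N+D\sqrt{|K|N})\big).\]
\end{thm}

The hypothesis holds with $3D$ in place of $D$ when $\diam(X)\leq D$. Exponential growth in $D$ is unavoidable, since there are hyperbolic surfaces of genus $g$ and diameter $O(\log g)$ \cite{BCP}. Applying the theorem to covers gives the following.

\begin{cor}\label{open}
Every finitely generated subgroup of the fundamental group of an $\RCD(0,N)$ space, compact or not, is generated by $e^{CN}$ elements.
\end{cor}

\subsection{Previously known results}

To our knowledge, the best explicit bound under a Ricci curvature hypothesis is due to Xu \cite{Xu}. He obtained $n^{n^{20n}}$ in the setting of Corollary \ref{open}, for smooth $n$-manifolds. Under non-negative sectional curvature, Gromov's short basis argument \cite{Gr} gives a bound exponential in $n$. Theorem \ref{linear} appears to be new in that case too.

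Several ideas below come from other work. The Fisher metric of the heat kernel, with its second and fourth moment bounds, is used by Ge \cite{Ge} and Koirala \cite{Ko} to study volume growth. Chow--Koirala \cite{CK} prove its monotonicity along Ricci flow and relate it to splitting. Writing the score of a sum as a conditional expectation is the method of Stam and Blachman \cite{Bl}. Comparing the rank of a linear system in two characteristics is the idea behind the rank inequalities of \cite{BKL}. Counting short generators at a well chosen base point is the strategy of \cite{KW}.

\subsection{Open problems}

We do not obtain the sharp constant in Theorem \ref{linear}.

\begin{con}
A compact $\RCD(0,N)$ space of rectifiable dimension $n$ satisfies $\gen(\pi_1(X))\leq n$.
\end{con}

For flat manifolds this is a conjecture of Dekimpe--Penninckx (see \cite{Ch}). We also do not know whether the factor $e^{CN}$ in Theorem \ref{effective} can be replaced by $CN$. The number $\varepsilon(N)$ comes from the Margulis lemma and is not effective.

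\subsection{Overview}

Section \ref{preamble} collects background and proves that the Fisher metric decreases in time. Its trace is at most $n$, so the total decrease over all scales is at most $n$. The errors in Section \ref{abelian} are charged to this decrease.

In Section \ref{abelian} we study covers with deck group $(\mathbb{Z}/p)^r$. At most scales, the deck transformation picked up by a Brownian path behaves like a Gaussian vector in a real vector space. A linear system of size $O(\log p)$ shows that this can produce only $O(n\log p)$ entropy. Section \ref{proofs} deduces Theorems \ref{linear} and \ref{finite}.

In Section \ref{exponential} we prove Theorem \ref{effective}, by showing that each scale carrying a short generator forces a definite decrease of the Fisher metric.

\section{Preamble}\label{preamble}

\subsection{Notation}

The letter $C$ denotes absolute constants, and $a\lesssim b$ means $a\leq Cb$. For random vectors or matrices, $\langle v,w\rangle=\E[v\cdot w]$ and $\|v\|^2=\langle v,v\rangle$, with the Hilbert--Schmidt product on matrices. Shannon entropy is denoted by $H$. We put $\tau(t)=1-e^{-2t}$, which is comparable to $t$ on $(0,6]$. Spaces are not points, so $n\geq1$.

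\subsection{Covers and groups}

An $\RCD(K,N)$ space is semi-locally simply connected \cite{Wa}. Its covers, with the lifted measure, are $\RCD(K,N)$ spaces of the same rectifiable dimension \cite[Section 2.3]{SZ}. For $K=-1$ and $r\leq R$, the Bishop--Gromov inequality \cite{BS} gives
\begin{equation}\label{BG}
\m(B_x(R))\leq(R/r)^{2N}e^{R\sqrt N}\m(B_x(r)).
\end{equation}

\begin{thm}[Deng--Santos-Rodr\'iguez--Zamora--Zhao \cite{DSZZ}]\label{margulis}
There are $\varepsilon_0(N)>0$ and $C_0(N)\in\mathbb{N}$ such that, if $X$ is an $\RCD(-1,N)$ space of rectifiable dimension $n$ and diameter $<\varepsilon_0$, then $\pi_1(X)$ has a subgroup of index $\leq C_0$ with a nilpotent basis of length $\leq n$.
\end{thm}

Such a subgroup has a normal series with at most $n$ cyclic factors, so each of its subgroups is generated by $n$ elements. The next result depends on the classification of finite simple groups.

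\begin{thm}[Guralnick \cite{Gu}, Lucchini \cite{Lu}]\label{sylow}
If every Sylow subgroup of a finite group $F$ is generated by $k$ elements, then $\gen(F)\leq k+1$.
\end{thm}

\subsection{Heat flow}

Let $X$ be an $\RCD(-1,N)$ space of rectifiable dimension $n$, with heat semigroup $P_t=e^{t\Delta}$. The heat kernel $k_t$ is positive, symmetric and locally Lipschitz. Gaussian bounds for $k_t$ and $\nabla k_t$ \cite{JLZ} justify the differentiations under integral signs below.

The tangent module has dimension $n$ \cite{BrS,GP}. We fix a measurable orthonormal frame and lift it to all covers, so gradients take values in $\mathbb{R}^n$. Statements about gradients hold almost everywhere. We use the following facts.

\begin{itemize}
\item[(H1)] $|\nabla P_tf|\leq e^tP_t|\nabla f|$ \cite{Sa}.
\item[(H2)] $(P_tf(x))^2\leq e^{d(x,y)^2/\tau(t)}P_t(f^2)(y)$ \cite{Li}.
\item[(H3)] $\int d(x,y)^2k_t(x,y)\,d\m(y)\lesssim Nt$ for $t\leq1$. This is a case of the space-time Wasserstein estimate of \cite{EKS}.
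\item[(H4)] If $X$ is compact and $\m(X)=1$, then $\int k_1(x,\cdot)\log k_1(x,\cdot)\,d\m\leq\diam(X)^2$. This is the regularization estimate for the EVI gradient flow of the entropy \cite{AGS}.
\item[(H5)] The Hodge heat semigroup on $1$-forms is self-adjoint and sends $\nabla f$ to $\nabla P_tf$. It has a kernel $k_t(x,y)\Pi_t(x,y)$, where $\Pi_t(x,y)$ maps vectors at $x$ to vectors at $y$ and has operator norm $\leq e^t$ \cite{Br}.
\end{itemize}

For bounded $f$ and a $C^2$ function $\varphi$ one has the usual interpolation formula
\begin{equation}\label{interp}
P_t\varphi(f)-\varphi(P_tf)=\int_0^tP_s\big(\varphi''(P_{t-s}f)|\nabla P_{t-s}f|^2\big)\,ds.
\end{equation}
Write $\Var_t f=P_t(f^2)-(P_tf)^2$. By (H1), the function $e^{2s}P_s|\nabla P_{t-s}f|^2$ is non-decreasing in $s$. Hence \eqref{interp} gives, for $t<T$,
\begin{equation}\label{poincare}
\tau(t)|\nabla P_tf|^2\leq\Var_tf\leq e^{2t}\tau(t)P_t|\nabla f|^2,\qquad
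\frac{\Var_t(P_{T-t}f)}{\tau(t)}\leq\frac{\Var_Tf}{\tau(T)}.
\end{equation}

\subsection{The Fisher metric}

Fix $x$ and let $y$ have density $k_t(x,\cdot)$. The \emph{score} is $s=\nabla_x\log k_t(x,y)$, and the \emph{Fisher metric} is $G_t(x)=\tau(t)\E[s\otimes s]$.

\begin{lem}\label{monotone}
For $t<T$ one has $0\leq G_T\leq G_t\leq1$ as symmetric matrices.
\end{lem}

\begin{proof}
We have $\E s=0$ and $\nabla P_tf(x)=\E[f(y)s]$. Therefore
\[v\cdot G_tv=\tau(t)\sup_f\frac{(v\cdot\nabla P_tf)^2}{\Var_tf},\]
where $f$ may be restricted to a countable dense family. The first inequality in \eqref{poincare} gives $G_t\leq1$. The last one gives
\[(v\cdot\nabla P_Tf)^2\leq (v\cdot G_tv)\frac{\Var_t(P_{T-t}f)}{\tau(t)}\leq(v\cdot G_tv)\frac{\Var_Tf}{\tau(T)}.\qedhere\]
\end{proof}

Let $\pi:Y\to X$ be a covering, with heat kernel $k^Y_t$, score $S$ and Fisher metric $G^Y_t$. Since $P_t(f\circ\pi)=(P_tf)\circ\pi$, the score of $X$ is $s=\E[S\mid\pi(y)]$. The \emph{fiber score} $\sigma=S-s$ thus satisfies
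\begin{equation}\label{fiber}
\tau(t)\E|\sigma|^2=\tr G^Y_t-\tr G_t.
\end{equation}

\section{Entropy of abelian covers}\label{abelian}

In this section $X$ is a compact $\RCD(-1,N)$ space of rectifiable dimension $n$ with $\m(X)=1$, and $Y\to X$ is a regular cover with finite abelian deck group $A$. A Borel section identifies $Y$ with $X\times A$.

An \emph{edge} of duration $t$ is a random triple $(x,y,g)$, where $x$ has law $\m$ and, given $x$, the pair $(y,g)$ has density $k^Y_t((x,0),(y,g))$. We call $g$ the \emph{label}, and we set
\[h(t)=H(g\mid x,y).\]

\begin{thm}\label{entropy}
If $A=(\mathbb{Z}/p)^r$ with $p$ prime, then $h(1)\lesssim n\log p$.
\end{thm}

\subsection{Trees of edges}

The reverse $(y,x,-g)$ of an edge is an edge. Consecutive edges $1$ and $2$ compose to an edge $12$, whose duration and label are the sums of theirs.

We use finite trees of edges, drawn successively from a root of law $\m$. By reversibility, the law of a tree does not depend on the root. We write $\mathcal{B}$ for the collection of all its vertices, which are points of $X$. Given $\mathcal{B}$, the labels are independent, and the law of each depends only on the endpoints of its edge.

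For an edge $(x,y,g)$ of duration $t$, let $S$, $s$ and $\sigma=S-s$ be the scores taken at the \emph{terminal} vertex $y$. Let $\Pi=\Pi_t((x,0),(y,g))$ be given by (H5) on $Y$, and put $\bar\Pi=\E[\Pi\mid x,y]$. Both have operator norm $\leq e^t$. The matrix $G^Y_t$ is $A$-invariant, so it descends to $X$. We have $\E[\sigma\mid x,y]=0$ and
\begin{equation}\label{moments}
\begin{gathered}
\E[S\mid y]=\E[s\mid y]=0,\qquad \E[S\otimes S\mid y]=G^Y_t(y)/\tau(t),\\
\E[s\otimes s\mid y]=\E[S\otimes s\mid y]=G_t(y)/\tau(t).
\end{gathered}
\end{equation}
These identities persist if we also condition on edges beyond $y$. This is the source of the orthogonality relations used below.

Consider consecutive edges $z\to x\to y$. Differentiating the Chapman--Kolmogorov identity, and using (H5), gives
\begin{equation}\label{stam}
\begin{gathered}
S_{12}=\E[S_2\mid\text{edge }12]=\E[\Pi_2S_1\mid\text{edge }12],\qquad \Pi_{12}=\E[\Pi_2\Pi_1\mid\text{edge }12],\\
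s_{12}=\E[s_2\mid z,y]=\E[\bar\Pi_2s_1\mid z,y].
\end{gathered}
\end{equation}

Put $\theta(t)=\int\tr G_t\,d\m$ and $\theta^Y(t)=\int\tr G_t^Y\,d\m$. By Lemma \ref{monotone}, both are non-increasing with values in $[0,n]$. For an edge of duration $t\leq3$, set
\[J(t)=\|\sigma\|^2=(\theta^Y(t)-\theta(t))/\tau(t)\lesssim n/t.\]

\begin{lem}\label{debruijn}
Let $Z$ be the image of the labels of a tree under a homomorphism to a finite abelian group. Then $H(Z\mid\mathcal{B})$ is $C^1$ in the durations of the edges that end at leaves. Its derivative in one of these durations is $\|\E[\sigma\mid\mathcal{B},Z]\|^2$, where $\sigma$ is the fiber score at that leaf. In particular $h'=J$. Moreover $h(0^+)=0$.
\end{lem}

\begin{proof}
Let $(x,y,g)$ be the edge in question, and condition on all vertices except $y$. Write $Z=Z_0+\psi(g)$ with $Z_0$ independent of $(y,g)$, and let $u_t(y,z)$ be the density of $(y,Z)$. For each $z$,
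\[u_t(y,z+\psi(g))=\sum_{g'}\mathbb{P}(Z_0=z-\psi(g'))\,k^Y_t((x,0),(y,g+g'))\]
is a zero or positive solution of the heat equation on $Y$. So the entropy of $u_t$ has derivative $\sum_z\int|\nabla u_t|^2/u_t$, which is continuous in all the durations. Its mean is $\|\E[S\mid\mathcal{B},Z]\|^2$. Subtracting the derivative $\|s\|^2$ of the mean entropy of $k_t(x,\cdot)$ gives the formula.

Finally, as $t\to0$, with probability tending to $1$ the point $(y,g)$ is the unique lift of $y$ nearest to $(x,0)$. Fano's inequality gives $h(t)\to0$.
\end{proof}

Let $\Theta=\theta+\theta^Y$. Errors will be measured by
\begin{align*}
\delta(a,b)&=a\big(\Theta(a)-\Theta(a+b)\big)+b\big(\Theta(b)-\Theta(a+b)\big)+nab,\\
\eta(a,b)&=\delta(a,b)+\sqrt{\delta(a,b)\,\delta(b,b)}.
\end{align*}
Since $\Theta$ is monotone and lies in $[0,2n]$, we have $\int_0^\infty(\Theta(t)-\Theta(ct))\,dt/t\leq2n\log c$ for $c>1$. Using $\log(1+x)\leq\sqrt x$ and Cauchy--Schwarz, we get for all $\alpha,\beta>0$
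\begin{equation}\label{summable}
\int_0^{3/(\alpha+\beta)}\eta(\alpha t,\beta t)\frac{dt}{t^2}\lesssim n\big(\alpha^{1/2}\beta^{1/2}+\alpha^{1/4}\beta^{3/4}\big).
\end{equation}

\subsection{Almost additivity of scores}

We first show that $G_t$ is close to a projection at most scales.

\begin{lem}\label{projection}
For $t\leq3$ one has $\int\tr G_t(1-G_t)\,d\m\lesssim\delta(t,t)/t$.
\end{lem}

\begin{proof}
Take edges $y\to x\to z$, each of duration $t$. Write
\[\epsilon=\delta(t,t)/t,\quad\tau=\tau(t),\quad G=G_t(x),\quad\beta=\tau s_1,\quad\phi=2\tau s_{12},\]
and let $W=e^{-t}\bar\Pi_2$, a contraction. Given $(x,z)$, the vector $\beta$ has mean zero and covariance $\tau G$.

Since $\tau(2t)\leq2\tau$, we have $\|\phi\|^2\geq2\tau\theta(2t)$. By \eqref{stam}, $\phi=\E[\tau s_2+\bar\Pi_2\beta\mid y,z]$, and the two summands are orthogonal. Thus $\mathsf e=\phi-\tau s_2-\bar\Pi_2\beta$ satisfies $\|\mathsf e\|^2=\tau\theta(t)+\|\bar\Pi_2\beta\|^2-\|\phi\|^2$. This gives
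\begin{equation}\label{p1}
\|\mathsf e\|^2+\tau\,\E\tr\big((1-W^TW)G\big)\lesssim\tau\epsilon.
\end{equation}

Let $\psi=\E[\phi\mid x,z]$. For fixed $z$, this is $P_t$ applied to $\phi$ and evaluated at $x$. Its derivative in $x$ is the matrix $Q=\E[\phi\otimes\beta\mid x,z]/\tau$. As $\langle\psi,\tau s_2\rangle=\langle\phi,\tau s_2\rangle=\|\phi\|^2/2$, we have $\|\psi\|^2\geq\|\phi\|^2-\tau\theta(t)$. Hence
\[\|\phi-\psi\|^2\leq\tau\theta(t),\qquad\|\psi\|^2\geq\tau\big(2\theta(2t)-\theta(t)\big).\]
Since $\E[\psi\mid z]=0$, the second inequality in \eqref{poincare} gives $\|Q\|^2\geq\theta(t)-C\epsilon$. Expanding the square,
\begin{equation}\label{p2}
\|\phi-\psi-Q\beta\|^2+\tau\|Q(1-G)^{1/2}\|^2=\|\phi-\psi\|^2-\tau\|Q\|^2\lesssim\tau\epsilon.
\end{equation}

On the other hand, $\phi-\psi=\bar\Pi_2\beta+\mathsf e-\E[\mathsf e\mid x,z]$ and $Q=\bar\Pi_2G+Q'$, where $Q'=\E[\mathsf e\otimes\beta\mid x,z]/\tau$. Since $G\leq1$, we have $\|Q'\beta\|^2\leq\tau\|Q'\|^2\leq\|\mathsf e\|^2$. Substituting in \eqref{p2} and using \eqref{p1},
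\[\|\bar\Pi_2(1-G)G^{1/2}\|^2+\|\bar\Pi_2G(1-G)^{1/2}\|^2\lesssim\epsilon.\]
The left side equals $e^{2t}\E\tr(W^TWG(1-G))$. Also $\E\tr((1-W^TW)G(1-G))\lesssim\epsilon$ by \eqref{p1}. Adding the two estimates proves the lemma.
\end{proof}

The point of the next lemma is that the inner products are as small as the \emph{square} of the error.

\begin{lem}\label{additive}
Let edges $1,2$ be consecutive, of durations $a,b$ with $T=a+b\leq3$, and put
\[f=T\sigma_{12}-b\sigma_2-a\Pi_2\sigma_1.\]
Then
\[\|f\|^2+b|\langle f,\sigma_2\rangle|+a|\langle f,\Pi_2\sigma_1\rangle|\lesssim\eta(a,b).\]
\end{lem}

\begin{proof}
Write $\delta=\delta(a,b)$ and $\omega(t)=t/\tau(t)$. The function $\omega$ is increasing, bounded and Lipschitz on $(0,3]$. Set
\[\mathsf e=TS_{12}-bS_2-a\Pi_2S_1,\qquad\bar{\mathsf e}=Ts_{12}-bs_2-a\bar\Pi_2s_1,\]
and $L(v)=e^{2b}\|v\|^2-\|\Pi_2v\|^2\geq0$. By \eqref{stam} and orthogonality,
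\[\|\mathsf e\|^2+a^2L(S_1)=b\omega(b)\theta^Y(b)+e^{2b}a\omega(a)\theta^Y(a)-T\omega(T)\theta^Y(T)\lesssim\delta.\]
In the same way, $\|\bar{\mathsf e}\|^2+a^2(e^{2b}\|s_1\|^2-\|\bar\Pi_2s_1\|^2)\lesssim\delta$. The last bracket is at least $\|(\Pi_2-\bar\Pi_2)s_1\|^2$. Since
\[f=\mathsf e-\bar{\mathsf e}+a(\Pi_2-\bar\Pi_2)s_1,\]
we conclude that $\|f\|^2\lesssim\delta$.

The last two terms of $f$ are orthogonal to $\sigma_2$. So, with $G=G_b(y)$ at the terminal vertex $y$,
\[\langle f,\sigma_2\rangle=\langle\mathsf e,(1-G)S_2\rangle-\langle\mathsf e,s_2-GS_2\rangle.\]
By \eqref{moments} and \eqref{stam}, the first term equals $\E\tr\big((1-G)(\omega(T)G^Y_T-\omega(b)G^Y_b)\big)$. By Lemma \ref{monotone}, its absolute value is $\lesssim\theta^Y(b)-\theta^Y(T)+na\leq\delta/b$. For the second term, \eqref{moments}, $G_b^Y\leq1$ and Lemma \ref{projection} give
\[\|s_2-GS_2\|^2\leq\E\tr G(1-G)/\tau(b)\lesssim\delta(b,b)/b^2.\]
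Hence $b|\langle f,\sigma_2\rangle|\lesssim\eta(a,b)$.

Finally, let $V=b\sigma_2+a\Pi_2\sigma_1$, so that $T\sigma_{12}=V+f$. Then
\[2\langle f,V\rangle=T^2J(T)-b^2J(b)-a^2e^{2b}J(a)+a^2L(\sigma_1)-\|f\|^2.\]
Here $0\leq L(\sigma_1)\leq L(S_1)$, because $L(S_1)=L(s_1)+L(\sigma_1)$. Also $t^2J(t)=t\omega(t)(\theta^Y-\theta)(t)$, so the first three terms add up to $O(\delta)$. Thus $|\langle f,V\rangle|\lesssim\delta$, and the bound on $a|\langle f,\Pi_2\sigma_1\rangle|$ follows.
\end{proof}

\subsection{Holonomy}

We now use commutativity to show that, on fiber scores, $\Pi$ hardly depends on the label. For consecutive edges of equal duration $t$, put
\[\ell(t)=\E\big[\sigma_1\cdot(e^{2t}-\bar\Pi_2^T\bar\Pi_2)\sigma_1\big]=e^{2t}J(t)-\|\bar\Pi_2\sigma_1\|^2.\]
Note that
\begin{equation}\label{loss}
\|(\Pi_2-\bar\Pi_2)\sigma_1\|^2=\|\Pi_2\sigma_1\|^2-\|\bar\Pi_2\sigma_1\|^2\leq\ell(t).
\end{equation}

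\begin{prop}\label{holonomy}
$\int_0^1\ell(t)\,dt\lesssim n$.
\end{prop}

\begin{proof}
Take three consecutive edges of durations $t,t,u\leq1$, and let $T=2t+u$. For fixed $t$, consider $\Phi(u)=H(g_1+g_3\mid\mathcal{B})$. We have $h(t)\leq\Phi(u)\leq h(t)+h(u)$, so $\Phi(0^+)=h(t)$. Adding the conditionally independent label $g_2$ does not decrease entropy, so
\begin{equation}\label{ends}
\Phi(1)\leq h(1+2t)\leq h(1)+Cnt.
\end{equation}

Let $f_{12|3}$, $f_{1|2}$ and $f_{1|23}$ be the errors of Lemma \ref{additive} for the indicated pairs of edges. Put
\[f=T\sigma_{123}-u\sigma_3-t\Pi_3\sigma_2-t\Pi_3\Pi_2\sigma_1=f_{12|3}+\Pi_3f_{1|2}.\]
Then $\|f\|^2\lesssim\eta(2t,u)+\eta(t,t)$. Since $f_{1|2}$ has mean zero given edge $3$, we have $u|\langle f,\sigma_3\rangle|=u|\langle f_{12|3},\sigma_3\rangle|\lesssim\eta(2t,u)$. By orthogonality, \eqref{stam} and Jensen's inequality,
\begin{align*}
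\langle f,\Pi_3\Pi_2\sigma_1\rangle&=T\langle\sigma_{123},\Pi_{23}\sigma_1\rangle-t\|\Pi_3\Pi_2\sigma_1\|^2\\
&\leq\langle f_{1|23},\Pi_{23}\sigma_1\rangle\leq C\eta(t,t+u)/t.
\end{align*}

Now average over the middle label:
\[U=\E[T\sigma_{123}\mid\mathcal{B},g_1,g_3]=u\sigma_3+t\zeta+\bar f,\]
where $\zeta=\Pi_3\bar\Pi_2\sigma_1$ and $\bar f=\E[f\mid\mathcal{B},g_1,g_3]$. The vector $\sigma_{123}$ depends on the labels only through $g_1+g_2+g_3$. As $A$ is abelian, $U$ is a function of $\mathcal{B}$ and $g_1+g_3$. So Lemma \ref{debruijn} gives
\[J(u)-\Phi'(u)\leq\Big\|\sigma_3-\frac U{t+u}\Big\|^2=\frac{\|t\sigma_3-t\zeta-\bar f\|^2}{(t+u)^2}.\]

We expand the numerator. First, $\langle\sigma_3,\zeta\rangle=0$ and $\|\zeta\|^2\leq e^{2(t+u)}J(t)-\ell(t)$. Second, $\langle\bar f,\sigma_3\rangle=\langle f,\sigma_3\rangle$. Third, by \eqref{loss},
\[2t\langle\bar f,\zeta\rangle=2t\langle f,\zeta\rangle\leq2t\langle f,\Pi_3\Pi_2\sigma_1\rangle+\tfrac12t^2\ell(t)+C\|f\|^2.\]
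Altogether,
\[(t+u)^2\big(J(u)-\Phi'(u)\big)\leq t^2J(u)+t^2J(t)-\tfrac12t^2\ell(t)+C\mathcal{E}(t,u),\]
where
\[\mathcal{E}(t,u)=(1+t/u)\,\eta(2t,u)+\eta(t,t)+\eta(t,t+u)+nt(t+u).\]
Divide by $(t+u)^2$ and integrate over $u\in(0,1)$. Using \eqref{ends} and $h(t)=\int_0^tJ$, we obtain
\[\tfrac14t\ell(t)\leq Cnt+tJ(t)+\int_0^1J(u)\Big(\frac{t^2}{(t+u)^2}-1_{u<t}\Big)du+C\int_0^1\frac{\mathcal{E}(t,u)}{(t+u)^2}\,du.\]

We integrate this against $dt/t$ on $(0,1)$. The integral
\[\int_0^1\Big(\frac{t^2}{(t+u)^2}-1_{u<t}\Big)\frac{dt}t=\log(1+u)+\frac u{1+u}-1\leq2u-1\]
converges absolutely, uniformly in $u$. So the two terms containing $J$ contribute at most $2\int_0^1uJ(u)\,du\lesssim n$. In the last term substitute $u=\lambda t$. By \eqref{summable}, it contributes
\[\lesssim n\int_0^\infty\frac{(1+\lambda^{-1})(\lambda^{1/2}+\lambda^{3/4})+(1+\lambda)^{3/4}}{(1+\lambda)^2}\,d\lambda\lesssim n.\qedhere\]
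\end{proof}

\subsection{Stars}

A \emph{star} is a family of edges $(x,y_i,g_i)$ of the same duration $t$ issuing from one vertex $x$. We write $\sigma_i$ for the fiber score at $y_i$, and $\sigma_i^-$ for the fiber score of the reversed edge, taken at $x$.

\begin{prop}\label{star}
Consider a star with edges $0,\dots,k-1$, where $2\leq k\leq7$. Let $\PP$ be the conditional expectation given $\mathcal{B}$ and all differences $g_i-g_j$. Then
\[\int_0^1\Big\|\PP\Big(\sigma_0-\Pi_0\sum_{j\neq0}\sigma_j^-\Big)\Big\|^2dt\lesssim n.\]
\end{prop}

\begin{proof}
Let $\Phi(t)$ be the entropy of the differences given $\mathcal{B}$. By Lemma \ref{debruijn} and symmetry, $\Phi'=k\|\PP\sigma_0\|^2$. Each $g_0-g_j$ is the label of the edge $y_j\to y_0$, of duration $2t$. Hence $\Phi(1)\leq(k-1)h(2)\leq(k-1)h(1)+Cn$.

Let $\sigma_{j0}$ be the fiber score of that edge. As in Lemma \ref{additive}, write $2t\sigma_{j0}=t\sigma_0+t\Pi_0\sigma_j^-+f_j$. Put
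\[V=\frac2k\sum_{j\neq0}\sigma_{j0},\qquad\nu=\sigma_0-\Pi_0\sum_{j\neq0}\sigma_j^-,\qquad F=\sum_{j\neq0}f_j.\]
Then $\PP V=V$ and $k(\sigma_0-V)=\nu-F/t$.

The summands of $\nu$ are orthogonal, so $\|\nu\|^2\leq kJ+Cn$. Also $\Pi_0\sigma_i^-$ is orthogonal to $f_j$ for $i\neq j$. Lemma \ref{additive} therefore gives $\|\sigma_0-V\|^2\leq J/k+C\eta(t,t)/t^2$. By Pythagoras,
\[\|\PP(\sigma_0-V)\|^2=\|\sigma_0-V\|^2-J+\|\PP\sigma_0\|^2\leq\frac{\Phi'-(k-1)J}{k}+C\frac{\eta(t,t)}{t^2}.\]
The right side has integral at most $Cn$ over $(0,1)$, by the bound on $\Phi(1)$ and \eqref{summable}. The same is true of $\|F/t\|^2$, and the result follows.
\end{proof}

\subsection{A linear system}

\begin{lem}\label{system}
For each prime $p$ there are a set $I$, a family $\mathcal{R}$ of non-empty subsets of $I$ of size $\leq6$, and a non-zero vector $c\in\mathbb{F}_p^I$ such that $|I|+|\mathcal{R}|\lesssim\log p$ and
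\begin{itemize}
\item[(a)] $\sum_{i\in R}c_i=0$ for all $R\in\mathcal{R}$;
\item[(b)] every $i\in I$ lies in a two-element member of $\mathcal{R}$;
\item[(c)] $\sum_{i\in I}\xi_i^2\lesssim\sum_{R\in\mathcal{R}}\big(\sum_{i\in R}\xi_i\big)^2$ for all $\xi\in\mathbb{R}^I$.
\end{itemize}
\end{lem}

\begin{proof}
We first build a system with small integer coefficients. For $p=2$ take the single equation $2u_0=0$. For odd $p$, write $p=\sum_{j=0}^La_j4^j$ with $a_j\in\{0,1,2,3\}$ and $a_L\neq0$, and take
\begin{gather*}
u_{j+1}-2u_j=0\quad(0\leq j<L),\qquad v_0=0,\qquad v_{L+1}=0,\\
2v_{j+1}-v_j-a_ju_j=0\quad(0\leq j\leq L).
\end{gather*}
Modulo $p$ this has the non-zero solution $u_j=2^j$, $v_j=2^{-j}\sum_{i<j}a_i4^i$.

For real $(u,v)$, let $\varrho$ be the Euclidean norm of the vector of left-hand sides. We claim that $|u|+|v|\lesssim\varrho$, which is clear for $p=2$. For odd $p$, solving the first recursion downwards gives $u_j=2^{j-L}u_L+u'_j$ with $|u'|\lesssim\varrho$. Solving the second one upwards gives $|v|\lesssim|u|+\varrho$ and
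\[v_{L+1}=\sum_ja_j2^{j-L-1}u_j+O(\varrho)=\frac{p}{2\cdot4^L}u_L+O(\varrho).\]
Since $p\geq4^L$ and $|v_{L+1}|\leq\varrho$, we get $|u_L|\lesssim\varrho$, and the claim follows.

Now let $I$ consist of three positive and three negative copies of each unknown. Put in $\mathcal{R}$ every pair formed by a positive and a negative copy of the same unknown. For each equation, add a set which contains, for each unknown with coefficient $q$, exactly $|q|$ of its copies with the sign of $q$. Let $c$ be the signed solution modulo $p$. Then (a) and (b) hold.

The pair sums control the discrepancies between copies of one unknown, and each unknown occurs in a bounded number of equations. So (c) follows from the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Take $I,\mathcal{R},c$ from Lemma \ref{system}, and add an index $0$ with $c_0=0$. Consider a star of duration $t$ indexed by $I\cup\{0\}$. Put
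\[Z=\sum_ic_ig_i\in A,\qquad\PP=\E[\,\cdot\mid\mathcal{B},Z],\qquad\xi_i=\PP\sigma_i^-.\]
Call a random vector $v$, depending on $t$, \emph{small} if $\int_0^1\|v\|^2dt\lesssim n$.

Let $R$ be a set of between $2$ and $7$ indices with $\sum_{i\in R}c_i=0$. Then $Z$ is a function of the differences of the labels in $R$ and of the labels outside $R$. Given $x$, the edges outside $R$ are independent of those in $R$. So by Proposition \ref{star} and Jensen's inequality,
\begin{equation}\label{row}
\PP\Big(\sigma_i-\Pi_i\sum_{j\in R\setminus\{i\}}\sigma_j^-\Big)\ \text{ is small for each }i\in R.
\end{equation}

\begin{center}
\textbf{Claim:} For each $R\in\mathcal{R}$, the vector $\xi_R=\sum_{j\in R}\xi_j$ is small.
\end{center}

Apply \eqref{row} to $R\cup\{0\}$ with $i=0$. Given $\mathcal{B}$, the label $g_0$ is independent of $Z$ and of the other labels. Hence $\PP\sigma_0=0$ and $\PP(\Pi_0\sigma_j^-)=\bar\Pi_0\xi_j$, so $\bar\Pi_0\xi_R$ is small. The matrix $M=e^{2t}-\bar\Pi_0^T\bar\Pi_0$ is non-negative and determined by $\mathcal{B}$. By Jensen's inequality, $\E[\xi_j\cdot M\xi_j]\leq\ell(t)$. Therefore
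\[\|\xi_R\|^2\leq\|\bar\Pi_0\xi_R\|^2+36\,\ell(t),\]
and the claim follows from Proposition \ref{holonomy}.

Applying Lemma \ref{system}(c) to each coordinate, we get
\[\int_0^1\sum_{i\in I}\|\xi_i\|^2dt\lesssim n\log p.\]
For each $i\in I$ choose a pair $\{i,j\}\in\mathcal{R}$. Each $j$ is chosen a bounded number of times. By \eqref{row}, \eqref{loss} and Proposition \ref{holonomy}, the vector $\PP\sigma_i-\bar\Pi_i\xi_j$ is small. Hence
\[\int_0^1\sum_{i\in I}\|\PP\sigma_i\|^2dt\lesssim n\log p.\]
By Lemma \ref{debruijn}, the left side is the value of $H(Z\mid\mathcal{B})$ at $t=1$. This is at least $h(1)$, because some $c_i$ is invertible modulo $p$ and the labels are independent given $\mathcal{B}$.
\end{proof}

\section{The linear bounds}\label{proofs}

\begin{proof}[Proof of Theorem \ref{finite}]
By scaling we may assume $K=-1$; the case $K=0$ follows by letting $K\uparrow0$.

Suppose first that the deck group is $A=(\mathbb{Z}/p)^r$. Normalize the measures on $X$ and $Y$ to have mass $1$. Let $\mathrm{Ent}_X$ and $\mathrm{Ent}_Y$ be the means over the base point of the integral in (H4), on $X$ and on $Y$. By the chain rule for entropy,
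\[r\log p-h(1)=\mathrm{Ent}_Y-\mathrm{Ent}_X\leq\diam(Y)^2.\]
Theorem \ref{entropy} gives $r\leq Cn+2\diam(Y)^2$.

In general, let $P$ be a $p$-subgroup of the deck group and $P'$ its Frattini subgroup. The cover $Y/P'\to Y/P$ is regular with deck group $(\mathbb{Z}/p)^{\gen(P)}$, and $\diam(Y/P')\leq\diam(Y)$. So $\gen(P)\leq Cn+2\diam(Y)^2$. Now apply Theorem \ref{sylow} to $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Rescale $X$ to an $\RCD(-1,N)$ space of diameter $\leq\sqrt{\varepsilon(N)}$. Let $\varepsilon_0$ and $C_0$ be given by Theorem \ref{margulis}, and choose $\varepsilon(N)$ with $\sqrt{\varepsilon(N)}<\min\{\varepsilon_0,1/(2\,C_0!)\}$.

Let $\Lambda$ be the normal core in $\pi_1(X)$ of the subgroup given by that theorem. It has index $\leq C_0!$, so $Y=\tilde X/\Lambda$ has diameter $\leq2\,C_0!\diam(X)\leq1$. For any $H\leq\pi_1(X)$, the group $H\cap\Lambda$ is generated by $n$ elements. The quotient $H/(H\cap\Lambda)$ embeds in the deck group of $Y\to X$, so it is generated by $Cn$ elements by Theorem \ref{finite}.
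\end{proof}

\section{The explicit bound}\label{exponential}

In this section $X$ is an $\RCD(-1,N)$ space, not necessarily compact. We need three standard estimates, and we include proofs to track their dependence on $N$.

\begin{lem}\label{kernel}
There is an absolute $C_1\geq1$ such that, for $t\leq1$ and $y$ with density $k_t(x,\cdot)$,
\begin{itemize}
\item[(a)] $\mathbb{P}(d(x,y)\geq R)\leq e^{-R^2/(C_1t)}$ whenever $R\geq C_1\sqrt{Nt}$;
\item[(b)] $k_{2t}(x,z)\geq e^{-d(x,z)^2/\tau(t)}\big/\big(8\,\m(B_x(C_1\sqrt{Nt}))\big)$ for all $z$;
\item[(c)] the score satisfies $\E|s|^4\lesssim n^2/t^2$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $f=\min\{d(x,\cdot),R\}$ and $a>0$. By (H1), the logarithmic derivative in $u$ of $P_ue^{aP_{t-u}f}$ is at most $e^2a^2$. With (H3) this gives $\E e^{af(y)}\leq\exp(Ca\sqrt{Nt}+e^2a^2t)$. Apply Markov's inequality and optimize in $a$.

(b) Let $B=B_x(C_1\sqrt{Nt})$, $k=k_t(x,\cdot)$ and $k'=k_t(z,\cdot)$. By duality, (H2) gives $\int k^2/k'\leq e^{d(x,z)^2/\tau(t)}$. By (a) and H\"older's inequality,
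\[\frac18\leq\Big(\int_Bk\Big)^3\leq\m(B)\int kk'\int\frac{k^2}{k'},\]
and $\int kk'=k_{2t}(x,z)$.

(c) For bounded positive $f$ and $f_u=P_{t-u}f$, Cauchy--Schwarz, Jensen and (H1) give
\[P_u(f_u^{-2/3}|\nabla f_u|^2)\geq e^{-2u}(P_tf)^{-2/3}|\nabla P_tf|^2.\]
So \eqref{interp} with $\varphi(x)=x^{4/3}$ yields $|\nabla P_tf|^2\lesssim t^{-1}(P_tf^{4/3})^{3/2}$. By duality, each coordinate of $s$ has fourth moment $\lesssim t^{-2}$.
\end{proof}

Fix $\tilde x$ in the universal cover $\tilde X$, lying over $x$, and give $g\in\pi_1(X)$ the norm $d(\tilde x,g\tilde x)$. A \emph{short basis} at $x$ is built by repeatedly choosing an element of least norm outside the subgroup generated so far.

\begin{prop}\label{drop}
There is an absolute $\lambda\in(0,1/4)$, a power of $1/2$, with the following property. Let $0<r\leq\sqrt N$, $t_0=\lambda^2r^2/N$ and $t_1=r^2/N$. If a short basis at $x$ has an element $g$ with norm in $[r,2r]$, then
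\[\avg_{B_x(\lambda r)}\tr(G_{t_0}-G_{t_1})\geq e^{-CN}.\]
\end{prop}

\begin{proof}
Constants are independent of $\lambda$ until it is fixed at the end. Let $\Gamma_0$ be the subgroup generated by the elements of norm $<r$. Then $g\notin\Gamma_0$. Let $\pi:Y=\tilde X/\Gamma_0\to X$ be the corresponding cover, and $x_1\in Y$ the image of $\tilde x$.

The map $\pi$ is injective on $U=B_{x_1}(r/2)$. It identifies $B=B_{x_1}(\lambda r)$ with $B_x(\lambda r)$. Using $g$, we see that each $y\in B$ has another point $y'$ in its fiber with $d(x_1,y')\leq3r$. For $z,y\in B$ put
\[a=k^Y_t(z,y),\qquad v=k_t(\pi z,\pi y),\qquad w=a/v\leq1.\]
By Lemma \ref{kernel}(b) and \eqref{BG}, there is $\mu=(\lambda/C)^{2N}$ such that
\begin{equation}\label{lower}
a\geq\mu/\m(B)\quad\text{for }t\in[t_0,t_1],\qquad k^Y_{t_1}(z,y')\geq\mu/\m(B).
\end{equation}
If $\lambda\leq1/(4C_1)$, Lemma \ref{kernel}(a) shows that $k^Y_{t_0}(z,\cdot)$ has mass at most $\epsilon=\exp(-N/(16C_1\lambda^2))$ outside $U$.

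\medskip
\emph{The function $w$ changes between $t_0$ and $t_1$.} At time $t_0$ we have $\int_B(v-a)\,d\m(y)\leq\epsilon$. At time $t_1$ we have $1-w\geq b/(a+b)$ with $b=\mu/\m(B)$, while $\int_Ba\,d\m(y)\leq1$. By \eqref{lower} and Jensen's inequality, for each $z\in B$,
\begin{equation}\label{change}
\avg_{y\in B}(1-w)\leq\epsilon/\mu\ \text{ at time }t_0,\qquad\avg_{y\in B}(1-w)\geq\mu/2\ \text{ at time }t_1.
\end{equation}

\emph{The gradient of $w$ is controlled by the decrease of $G$.} Consider the scores at $z\in B$ at time $t_0$, and let $R>0$. For $y\in U$ define $V(\pi y)=S(y)1_{|S(y)|\leq R}$, and put $V=0$ off $\pi(U)$. Since $s=\E[S\mid\pi y]$,
\[\E|\sigma|^2\leq\E|S-V|^2\lesssim R^{-2}\E|S|^4+R^2\epsilon.\]
Optimizing in $R$ and using Lemma \ref{kernel}(c) gives $\E|\sigma|^2\lesssim n\sqrt\epsilon/t_0$. Now apply \eqref{fiber} and Lemma \ref{monotone}, on both $Y$ and $X$. For all $t\in[t_0,t_1]$, the fiber score at $z$ at time $t$ satisfies
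\[\tau(t)\E|\sigma|^2\leq\tr G^Y_{t_0}-\tr G_{t_1}\leq Cn\sqrt\epsilon+\tr(G_{t_0}-G_{t_1}).\]
Let $\Lambda$ be the average of the right side over $z\in B$. For $y\in B$ we have $\sigma=\nabla_z\log w$, so $|\nabla_zw|\leq|\sigma|$. With \eqref{lower} and $\tr G_t\leq n$, this gives
\begin{equation}\label{gradients}
\avg_{B\times B}|\nabla_zw|^2\lesssim\frac{\Lambda}{\mu t_0},\qquad\avg_{B\times B}|\nabla_z\log v|^2\lesssim\frac n{\mu t_0}.
\end{equation}

\emph{Conclusion.} In the variable $z$, the function $w$ solves $\partial_tw=\Delta w+2\nabla\log v\cdot\nabla w$ weakly. Test this with $\chi=(1-d(x_1,\cdot)/(\lambda r))_+$. This function satisfies $|\nabla\chi|\leq t_0^{-1/2}$, and $\avg_B\chi\geq e^{-CN}$ by \eqref{BG}. Averaging in $y$, integrating over $[t_0,t_1]$, and using \eqref{change} and \eqref{gradients}, we get
\[\tfrac12\mu e^{-CN}-\epsilon/\mu\leq C\,\frac{t_1}{t_0}\,\frac{\sqrt{n\Lambda}}{\mu}=\frac{C\sqrt{n\Lambda}}{\lambda^2\mu}.\]
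We have $\log(1/\epsilon)=N/(16C_1\lambda^2)$ and $\log(1/\mu)=2N\log(C/\lambda)$, and $n\leq N$. So for a small enough absolute $\lambda$, the term $\epsilon/\mu$ is at most half of the first term. This gives $\Lambda\geq\lambda^4\mu^4e^{-CN}$. Decreasing $\lambda$ if needed, the term $Cn\sqrt\epsilon$ in $\Lambda$ is at most half of this lower bound. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{effective}]
By scaling we may assume $K=-1$; the case $K=0$ follows by letting $K\uparrow0$. Put $\rho=\min\{D,\sqrt N\}$, $r_j=2^{-j}\rho$ and
\[F_j=\tr\big(G_{\lambda^2r_j^2/N}-G_{r_j^2/N}\big),\qquad j\geq0.\]
By Lemma \ref{monotone}, $F_j\geq0$ and $\sum_jF_j\lesssim n$ almost everywhere, because the sum telescopes. By Fubini's theorem and \eqref{BG},
\[\int_{B_{x_0}(\rho)}\sum_j\avg_{B_x(\lambda r_j)}F_j\,d\m(x)\leq e^{CN}\int_{B_{x_0}(2\rho)}\sum_jF_j\,d\m\leq e^{CN}\m(B_{x_0}(\rho)).\]
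So there is $x\in B_{x_0}(\rho)$ with $\sum_j\avg_{B_x(\lambda r_j)}F_j\leq e^{CN}$.

Take a short basis at $x$. Its elements have norm $\leq3D$, since the loops of length $\leq3D$ at $x$ generate $\pi_1(X)$. By Proposition \ref{drop}, at most $e^{CN}$ of the intervals $[r_j,2r_j]$ contain the norm of a basis element. A further $C(1+D)$ dyadic intervals cover $[\rho,3D]$.

Distinct basis elements with norms in $[r,2r]$ send $\tilde x$ to points at distance $\geq r$ from each other. By \eqref{BG} on $\tilde X$, there are at most $6^{2N}e^{3r\sqrt N}$ of them. Summing over the intervals gives $\gen(\pi_1(X))\leq\exp(C(N+D\sqrt N))$.
\end{proof}

\end{document}
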